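\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Con}{\mathrm C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\tn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title{KPZ equation limit of random unitary circuits at fixed local dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

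\begin{document}

\begin{abstract}
We study a one-dimensional brickwork circuit of independent Haar gates with fixed local dimension $q\ge2$, qubits included, and determine how a spreading operator fluctuates from one circuit to another. The position of the operator front has Gaussian fluctuations of order $t^{1/4}$, and the out-of-time-order correlator (OTOC) is self-averaging across the front. This proves conjectures of Nahum, Vijay and Haah. At distance of order $t^{3/4}$ ahead of the front, the logarithm of the OTOC converges to the KPZ equation with narrow wedge initial data. The second R\'enyi entropy of a high-temperature product state converges to the KPZ equation with flat initial data. No parameter of the circuit is scaled. The proof combines the tilting and martingale method of Das, Drillick and Parekh with a dissipation identity for operator entanglement, which makes up for the lack of a Markov property.
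\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
Random unitary circuits are a standard model of chaotic many-body quantum dynamics, and their averaged behavior is well understood. After averaging over the gates, the right end of a spreading operator performs a biased random walk \cite{NVH,KRPS}. The averaged OTOC therefore has a front of width $t^{1/2}$, moving at the butterfly velocity $v$. Much less is known about a single realization of the circuit, for which there are two sets of predictions.

The first concerns operators. Nahum, Vijay and Haah \cite[Section II]{NVH} conjectured that the fluctuations of the density $\rho$ of right endpoints are described by
\begin{equation}\label{nvh}
\partial_t\rho=\tfrac D2\partial_x^2\rho-\partial_x\big((v+\sqrt\sigma\,\Xi)\rho\big),
\end{equation}
where $\Xi$ is a space-time white noise. From this they predicted that the center of the front fluctuates on the scale $t^{1/4}$. They also conjectured that the OTOC agrees asymptotically with the tail of $\rho$, without any averaging. They proved bounds far from the front and gave a heuristic argument near it.

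The second concerns entanglement. Nahum, Ruhman, Vijay and Haah \cite{NRVH} predicted that its growth is governed by the Kardar--Parisi--Zhang (KPZ) equation. For Haar gates in a regular brickwork, the simulations in \cite{KRPS} suggested that KPZ fluctuations are absent. Zhou and Nahum \cite{ZN} then argued that they are present, using a replica expansion for large local dimension $q$.

Recent rigorous work on individual circuits includes lower bounds on the variance of OTOCs \cite{MMMO} and an efficient classical algorithm for them in one dimension \cite{LMWMA}. To our knowledge, no limit law for the circuit-to-circuit fluctuations of the front, the OTOC or the R\'enyi entropy has been proved for Haar brickwork circuits at any fixed $q$.

In this paper we prove the $t^{1/4}$ law and the self-averaging conjecture, and we derive the KPZ equation, for every $q\ge2$. The two sets of predictions are linked by the fact that \eqref{nvh} formally describes a diffusion in a time-dependent random medium. For such diffusions, the KPZ equation was predicted to appear at distance $t^{3/4}$ from the bulk \cite{LDT,BLD}. Das, Drillick and Parekh proved this for sticky Brownian motion \cite{DDP}; see \cite{DDP2,Par} for random walks. We use their method.

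\subsection{The model: Haar brickwork circuits}
Fix $q\ge2$ and place a copy of $\mathbb C^q$ at each site of $\mathbb Z$. An \emph{operator} always acts on finitely many sites. The inner product $\langle A,B\rangle$ is the normalized trace of $A^\dagger B$, and $\|A\|^2=\langle A,A\rangle$. Tensor products of generalized Pauli matrices, called \emph{strings}, form an orthonormal basis of unitaries. The \emph{endpoint} of a string is the rightmost site where it is not the identity. For $S\subset\mathbb Z$, let $\Pi_S$ be the orthogonal projection onto operators that are the identity on $S$.

Call $(t,x)\in\mathbb Z_{\ge0}\times\mathbb Z$ a \emph{gate} if $x-t$ is even, and a \emph{cut} otherwise. To each gate attach an independent Haar unitary $U_{t,x}\in\mathrm U(q^2)$ acting on the sites $\{x,x+1\}$. Given a traceless operator $O=O(0)$, let $O(t+1)$ be the conjugate of $O(t)$ by $\bigotimes_xU_{t,x}$. Define
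\[
F(t,y)=\|\Pi_{(y,\infty)}O(t)\|^2,\qquad T(t,y)=\|O\|^2-F(t,y),\qquad w(t,y)=F(t,y)-F(t,y-1).
\]
Thus $w(t,y)$ is the weight of the strings with endpoint $y$; it is the density $\rho$ of \eqref{nvh}. Fix a traceless $V\in\mathrm U(q)$, and let $V_x$ be its copy at site $x$. The OTOC is
\[
C(t,x)=\tfrac12\|[O(t),V_x]\|^2 .
\]
If $V_x$ is replaced by a Haar unitary on all the relevant sites to the right of $y$, the average over that unitary is exactly $T(t,y)$. Finally put
\[
r=\frac1{q^2+1},\qquad v=1-2r,\qquad D=4r(1-r),\qquad g_\tau(\chi)=\frac{e^{-\chi^2/2D\tau}}{\sqrt{2\pi D\tau}}.
\]

\subsection{Main results}
Fix $c\in\R$. For large $N$ set
\[
\theta=cN^{-1/4},\qquad m=(1-r)e^\theta+re^{-\theta},\qquad r_\theta=re^{-\theta}/m,\qquad v_\theta=1-2r_\theta .
\]
For $\tau>0$ and $\chi\in\R$, let $t_N=\lfloor N\tau\rfloor$, and let $(t_N,y_N)$ be a cut with $y_N$ nearest to $v_\theta t_N+\sqrt N\chi$. Note that $y_N-vt_N=cD\tau N^{3/4}+O(\sqrt N)$. The symbol $\Rightarrow$ denotes convergence in law, jointly over any finite set of points $(\tau,\chi)$. All the results below hold with one and the same constant $\sigma=\sigma(q)\in(0,\infty)$.

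\begin{thm}[Fluctuations of the front]\label{t:front}
Let $O$ be traceless and supported on site $0$, with $\|O\|=1$. Take $c=0$.
\begin{enumerate}
\item[(a)] As $t\to\infty$, $t^{-1/4}\big(\sum_yy\,w(t,y)-vt\big)$ converges in law to a centered Gaussian with variance $\sigma/\sqrt{\pi D}$.
\item[(b)] $N^{1/4}(T-\E T)(t_N,y_N)\Rightarrow\sqrt\sigma\int_0^\tau\int_\R g_{\tau-s}(\chi-y)g_s(y)\,\Xi(ds,dy)$.
\item[(c)] $C(t_N,y_N)-T(t_N,y_N)\to0$ in $L^1$. In particular $C(t_N,y_N)\to\int_\chi^\infty g_\tau$ in $L^1$.
\end{enumerate}
\end{thm}

For $c\ne0$ the limit is the stochastic heat equation
\begin{equation}\label{she}\tag{SHE}
\partial_\tau Z=\tfrac D2\partial_\chi^2Z+c\sqrt\sigma\,Z\,\Xi .
\end{equation}
Started from $\delta_0$ or from the constant $1$, its solution is strictly positive \cite{Mue,MF}, and $\log Z$ is the Cole--Hopf solution of the KPZ equation.

\begin{thm}[KPZ limit of the OTOC]\label{t:otoc}
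Let $O$ be as above, and let $Z$ solve \eqref{she} from $\delta_0$. If $c>0$, then
\[
\log C(t_N,y_N)+\theta y_N-t_N\log m+\log(|c|N^{1/4})\ \Rightarrow\ \log Z(\tau,\chi).
\]
The same holds with $T$ in place of $C$. If $c<0$, it holds with $F$ in place of $C$.
\end{thm}

\begin{thm}[KPZ limit of the R\'enyi entropy]\label{t:ent}
Take $c=-1$, and run the circuit on the chain $[-N^2,N^2]$. Start from a product state whose one-site density matrix $\rho_N$ satisfies $q\tr\rho_N^2=\exp(N^{-1/4})$. Let $S_2(t,y)$ be the second R\'enyi entropy of $[-N^2,y]$ at time $t$. Then
\[
S_2(t_N,y_N)-S_2(0,y_N)+t_N\log m\ \Rightarrow\ -\log Z(\tau,\chi),
\]
where $Z$ solves \eqref{she} from the constant $1$.
\end{thm}

By purifying the initial state with ancillas to the right of the chain, one may read $S_2$ as the entanglement entropy of a pure state whose entanglement slope is close to maximal.

The central result behind these theorems allows general initial data. For a sequence of traceless operators $O_N$, define
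\[
\nu_N=\sum_ye^{\theta y}w(0,y)\,\delta_{y/\sqrt N},\qquad \cU^N(t,y)=N^{1/4}e^{\theta y}m^{-t}\,(T-\E T)(t,y).
\]

\begin{thm}[Weak convergence]\label{t:main}
Let $c\in\R$. Suppose that $\sup_{N,z}\nu_N([z,z+1])<\infty$ and that $\nu_N\to\mu$ vaguely. Put $\bar Z(\tau,\cdot)=g_\tau*\mu$. Then $\cU^N(t_N,y_N)\Rightarrow\cU(\tau,\chi)$, where $\cU$ is the solution of
\begin{equation}\label{mild}
\cU(\tau,\chi)=\sqrt\sigma\int_0^\tau\!\!\int_\R g_{\tau-s}(\chi-y)\,(\bar Z+c\,\cU)(s,y)\,\Xi(ds,dy).
\end{equation}
\end{thm}

Note that $Z=\bar Z+c\,\cU$ is the mild solution of \eqref{she} started from $\mu$.

\begin{rk}
(a) The proofs use only two properties of the gate law: it is a unitary 2-design, and it has full support. The theorems hold for every such law, with $\sigma$ depending on the law.

(b) By \cite{ACQ}, letting $\tau\to\infty$ after $N\to\infty$ in Theorem \ref{t:otoc} gives GUE Tracy--Widom fluctuations.

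(c) Theorem \ref{t:ent} is a crossover result. We do not prove the prediction of \cite{NRVH} that a fixed pure product state has $t^{1/3}$ entanglement fluctuations, and we do not treat the von Neumann entropy. We also have no closed formula for $\sigma$.
\end{rk}

\subsection{Issues with the replica and Markovian techniques}
The $k$th moment of $T$ is a sum over permutations of $2k$ copies of the circuit, with weights of both signs \cite{ZN}. At $q=2$ there is no small parameter with which to control this sum. In any case, the moments of \eqref{she} grow too fast to determine its law.

The results of \cite{DDP,DDP2,Par} do not apply either. They require an environment that is independent in time, and they obtain the noise strength from the Markovian two-point motion. Here $w$ is not Markov: the way a gate splits the endpoint weight depends on the internal state of the operator, and so on its whole past. This matters for the answer. Random Clifford gates give the same averaged equation as Haar gates, yet they move a single string, whose endpoint fluctuates on the scale $t^{1/2}$.

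\subsection{Proof idea}
\subsubsection{Tilting}
The tail $T$ solves an exact discrete heat equation, forced by a martingale noise $\xi$ that we never compute. Following \cite{DDP}, we apply an exponential change of measure to the averaged walk. With $\theta$ of order $N^{-1/4}$, this turns a conservative noise of order one into a weak multiplicative noise. As in \cite{DDP}, and earlier in \cite{BG,KS}, the limit is then characterized by a martingale problem. The main task is to identify the quadratic variation.

\subsubsection{Loss of memory}
We must show that $\xi^2$ averages to a constant times the square of the local endpoint density, whatever the internal state. View $O$ as a vector in a tensor product over sites, and let $h_y$ be its purity across the cut $y$. This quantity measures operator entanglement \cite{PP}. We show that $h$ satisfies the \emph{same} heat equation as $T$, minus a nonnegative dissipation term which dominates the conditional variance of $\xi$. The calculation is of the kind used in decoupling theorems \cite{DBWR}.

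The identity applies also to the difference of two states, where it is a stability estimate. Applied to a single state, it forces the purity behind the front to become small. Together, these two facts show that operators with similar endpoint profiles eventually generate nearly the same noise.

\subsection*{Organization}
Section \ref{s:gate} treats a single gate, and Section \ref{s:mem} proves the loss of memory. Section \ref{s:tilt} introduces the tilt and gives moment bounds. Section \ref{s:qv} identifies the quadratic variation, and Section \ref{s:mp} solves the martingale problem. Section \ref{s:local} compares $C$ with $T$.

\subsection*{Notation and conventions}
Constants $\Con$ may change from line to line. They may depend on $q$, on $c$, on a time horizon $\tau_0$ and on the bound for $\nu_N$; subscripts show further dependence. The $\sigma$-field $\cF_t$ is generated by the layers before time $t$. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm and $|\cdot|_p$ for the $\ell^p$ norm. Sums over $x$ or $y$ at a given time run over gates or cuts, as appropriate. The random walk $S_j$ steps by $+1$ with probability $1-r$ and by $-1$ with probability $r$, and $P^0_j$ is the law of $S_j$.

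\section{The endpoint equation and gate estimates}\label{s:gate}

In this section we derive the heat equation for $F$, and then prove the dissipation identity for one gate.

\subsection{The endpoint equation}
Let $\cH_I$ be the Hilbert space of operators on a finite set $I$. For $I=\{x,x+1\}$, let $G$ be the unitary map $A\mapsto U_{t,x}AU_{t,x}^\dagger$ on $\cH_I$. These maps fix the identity and act irreducibly on the traceless subspace $\cH_I^\circ$. This subspace has dimension $q^4-1$, and on it $\Pi_x$ and $\Pi_{x+1}$ have rank $q^2-1$. By Schur's lemma,
\begin{equation}\label{schur}
\E[G^{-1}\Pi_iG]=r\,\Id+(1-r)\Pi_I,\qquad i\in I .
\end{equation}

For a gate $(t,x)$, let $W(t,x)=F(t,x+1)-F(t,x-1)$. This is the squared norm of the component of $O(t)$ with endpoints in $\{x,x+1\}$. Layer $t$ keeps the endpoints of this component in $\{x,x+1\}$. The fraction of its weight that ends at $x$ after the layer is
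\[
B(t,x)=\Tr(\Pi_{x+1}G\Gamma G^{-1})\in[0,1].
\]
Here $\Gamma$ is the normalized reduced density matrix of the component on $\cH_I^\circ$, chosen arbitrarily if $W=0$. It is $\cF_t$-measurable. So, given $\cF_t$, the variables $B(t,x)$ are independent with mean $r$. With $\xi=(B-r)W$, we obtain
\begin{align}
F(t+1,x)&=(1-r)F(t,x-1)+rF(t,x+1)+\xi(t,x),\label{Feq}\\
W(t+1,x)&=(1-r)W(t,x-1)+rW(t,x+1)-\xi(t,x-1)+\xi(t,x+1).\label{Weq}
\end{align}

\begin{lem}\label{l:gap}
There is $\kappa<r(1-r)$ such that $\E[(B(t,x)-r)^2\mid\cF_t]\le\kappa$ for every initial operator.
\end{lem}

\begin{proof}
For fixed $\Gamma$, $B$ is a continuous function on a connected group, with mean $r$. It therefore takes the value $r$, and so $\E[B(1-B)]>0$. This quantity is continuous in $\Gamma$, which ranges over a compact set. Since $\operatorname{Var}B=r(1-r)-\E[B(1-B)]$, the claim follows.
\end{proof}

We also need to control long runs of identities inside the operator. For $y\le z$ put $H(t;y,z)=\|\Pi_{(y,z]}O(t)\|^2$. Let $y_j^-=y-S_j$ and $y_j^+=z+S'_j$, where $S$ and $S'$ are independent copies of the walk. Let $\vartheta$ be the first time at which $y^-_j=y^+_j$. The next lemma is the domain wall representation of \cite{NVH}.

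\begin{lem}\label{l:holes}
Let $(u,y)$ and $(u,z)$ be cuts with $y<z$. Then $\P(\vartheta<\infty)=q^{-2(z-y)}$, and
\begin{equation}\label{dual}
\E H(u;y,z)=\E[H(0;y_u^-,y_u^+);\vartheta>u]+\|O\|^2\,\P(\vartheta\le u).
\end{equation}
If $O$ is supported in $(-\infty,\ell]$, then
\begin{equation}\label{holes}
\E[H(u;y,z)-F(u,y)]\le\E[T(0,y_u^-);\vartheta\le u]+\|O\|^2\,\P(y_u^+<\ell).
\end{equation}
\end{lem}

\begin{proof}
In the last layer, only the gates at $y$ and $z$ fail to commute with $\Pi_{(y,z]}$. Applying \eqref{schur} to both gives one step of the pair of walks, and iteration gives \eqref{dual}. Half the distance between the walks goes up with probability $(1-r)^2$ and down with probability $r^2$. This gives the collision probability. For \eqref{holes}, subtract $\E F(u,y)=\E F(0,y_u^-)$, and note that $H(0;y',z')=F(0,y')$ when $z'\ge\ell$.
\end{proof}

\subsection{The dissipation identity}
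Equip $\End(\cH_I)$ with its trace $\Tr$ and its Hilbert--Schmidt norm. Let $\Lambda_{A,B}$ be the map $O\mapsto AOB^\dagger$. As $A$ and $B$ range over strings on $I$, these maps form an orthogonal basis, and
\[
\|\Lambda_{A,B}\|_\HS^2=q^{2|I|},\qquad\Lambda_{1,1}=\Id,\qquad\Pi_I=q^{-2|I|}\sum_A\Lambda_{A,A}.
\]
Let $\cK_I$ be the span of $\Pi_I$ and of all the maps $\Lambda_{A,1}$ and $\Lambda_{1,B}$. Its orthogonal complement is
\begin{equation}\label{Kperp}
\cK_I^\perp=\Big\{\sum_{A,B\ne1}c_{AB}\Lambda_{A,B}\ :\ \sum_Ac_{AA}=0\Big\}.
\end{equation}

\begin{lem}\label{l:diss}
Let $I=\{x,x+1\}$. There is a nonnegative quadratic form $\fD$ on $\End(\cH_I)$, with null space exactly $\cK_I$, such that
\begin{equation}\label{diss}
\E\|\Tr_x(GXG^{-1})\|_\HS^2=(1-r)\|X\|_\HS^2+r|\Tr X|^2-\fD(X).
\end{equation}
Moreover, $\operatorname{Var}\Tr(\Pi_{x+1}GXG^{-1})\le\Con\,\fD(X)$.
\end{lem}

\begin{proof}
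To $X=\sum c_{AB}\Lambda_{A,B}$ associate $\hat X=\sum c_{AB}|A\rangle\langle B|$. This correspondence commutes with conjugation by $G$. Since $\Tr_x$ kills $\Lambda_{A,B}$ unless both strings are the identity at $x$, we have
\[
\|X\|_\HS^2=q^4\|\hat X\|_\HS^2,\qquad\Tr X=q^4c_{11},\qquad\|\Tr_xX\|_\HS^2=q^6\|\Pi_x\hat X\Pi_x\|_\HS^2 .
\]
The projection $G^{-1}\Pi_xG$ fixes $1$. It restricts to a projection $e$ on $\cH_I^\circ$, and $\E e=r\,\Id$ by \eqref{schur}. Let $X^\circ$ be the compression of $\hat X$ to $\cH_I^\circ$. Decomposing $\hat X$ into four blocks, the left side of \eqref{diss} equals
\[
q^6\Big(r\|\hat X\|_\HS^2+(1-r)|c_{11}|^2-r\|X^\circ\|_\HS^2+\E\|eX^\circ e\|_\HS^2\Big).
\]
Since $1-r=rq^2$, the identity \eqref{diss} holds with
\[
\fD(X)=q^6\big(r\|X^\circ\|_\HS^2-\E\|eX^\circ e\|_\HS^2\big)=\tfrac12q^6\,\E\|eX^\circ-X^\circ e\|_\HS^2 .
\]

We have $X\in\cK_I$ exactly when $X^\circ$ is scalar, and then $\fD(X)=0$. Conversely, suppose $\fD(X)=0$. Then $X^\circ$ preserves every space $E_U=\{U^\dagger(1\otimes A)U:\tr A=0\}$, and all intersections of such spaces. If $U$ is the controlled shift $|j,k\rangle\mapsto|j+k,k\rangle$, then $E_U\cap E_1$ consists of the $1\otimes A$ with $A$ traceless and diagonal. Intersect the conjugates of this space by all unitaries on the second site that fix $|0\rangle$. What remains is the line spanned by $A_0=1\otimes(|0\rangle\langle0|-q^{-1})$. Hence every conjugate of $A_0$ is an eigenvector of $X^\circ$. The eigenvalue is constant because the group is connected, and the conjugates span $\cH_I^\circ$ by irreducibility. So $X^\circ$ is scalar.

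Finally, $\Id$ and $\Pi_I$ commute with $G$, while $\Pi_{x+1}$ is orthogonal to $\Lambda_{A,1}$ and $\Lambda_{1,A}$ for traceless $A$. The variance is therefore a nonnegative quadratic form that vanishes on $\cK_I$. In finite dimension, such a form is bounded by a multiple of $\fD$.
\end{proof}

\section{Loss of memory at the front}\label{s:mem}

The goal of this section is Proposition \ref{p:loc}, which says that the average size of the noise is determined by the local endpoint density. The parameter $N$ plays no role here. The large parameter is an integer $s$.

\subsection{The heat equation for the purity}
Regard $O(t)$ as a vector in $\bigotimes_y\cH_{\{y\}}$. Let $R_{y,z}(t)$ be the partial trace of $|O(t)\rangle\langle O(t)|$ onto the sites $(y,z]$, and set $h_{y,z}=\|R_{y,z}\|_\HS^2\le\|O\|^4$. We omit $z$ when $z=\infty$. This case is still finite-dimensional, since $O(t)$ is the identity on all but finitely many sites.

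Lemma \ref{l:diss} extends to $X\in\End(\cH_I)\otimes\End(\cH_J)$, for $J$ disjoint from $I$, by expanding in an orthonormal basis of the second factor and summing. Write $\fD_{x,z}(t)$ for the resulting form evaluated at $R_{x-1,z}(t)$. In layer $t$, the gates to the left of $x$ disappear under the partial trace. The gates to the right act unitarily and fix the identity operator. Therefore
\begin{equation}\label{heq}
\begin{aligned}
\E[h_x(t+1)\mid\cF_t]&=(1-r)h_{x-1}(t)+rh_{x+1}(t)-\fD_x(t),\\
\E[\xi(t,x)^2\mid\cF_t]&\le\Con\,\fD_x(t).
\end{aligned}
\end{equation}
Lemma \ref{l:diss} does not require $X$ to be positive. So for two operators $O,O'$ evolving under the same gates, \eqref{heq} also holds with $R$ replaced by $R-R'$ and $\xi$ by $\xi-\xi'$.

We sum such relations against the weight $\omega(y)=1/\cosh(y/\sqrt s)$.

\begin{lem}\label{l:sum}
Let $f\ge0$ be a bounded function on cuts, and let $d\ge0$ be a function on gates. Suppose that
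\[
f(u+1,x)\le(1-r)f(u,x-1)+rf(u,x+1)-d(u,x)
\]
for $u_0\le u<u_1$, where $u_1-u_0\le4s$. Then for every $y_0\in\R$,
\[
\sum_{u_0\le u<u_1}\sum_x\omega(x-vu-y_0)\,d(u,x)\le\Con\sum_y\omega(y-vu_0-y_0)\,f(u_0,y).
\]
\end{lem}

\begin{proof}
We have $|\omega''|\le\omega/s$, and $S_1-v$ is bounded and centered. Hence
\begin{equation}\label{omega}
\E\,\omega(y+S_1-v)\le(1+\Con/s)\,\omega(y).
\end{equation}
Multiply the hypothesis by $\omega(x-v(u+1)-y_0)$, sum over $x$, use \eqref{omega}, and iterate.
\end{proof}

By \eqref{Feq} and Lemma \ref{l:gap}, for any constant $b$ the lemma applies to $f=\E(F-b)^2$ and $d=(r(1-r)-\kappa)\E W^2$. This gives the energy estimate
\begin{equation}\label{energy}
\sum_{u<4s}\sum_x\omega(x-vu-y_0)\,\E W(u,x)^2\le\Con\sum_y\omega(y-y_0)\,(F(0,y)-b)^2 .
\end{equation}

The next lemma says that a large purity must be explained either by a long run of identities or by dissipation in the near future.

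\begin{lem}\label{l:window}
Let $\|O\|\le1$, let $L\ge2$ be even, and put $M=4L$. For every gate $(u,x)$ and every $z\in[x+3M,\infty]$,
\[
h_{x-1,z}(u)\le H(u;x-1,x+L-1)^2+\Con q^{-L}+\Con_L\,\E[\fD_{x,z}(u+M)\mid\cF_u].
\]
\end{lem}

\begin{proof}
Let $I=\{x,\dots,x+L-1\}$. Write $X=R_{x-1,z}(u)=X_1+X_2$, where the factor of $X_1$ on $I$ lies in $\cK_I$ and that of $X_2$ lies in $\cK_I^\perp$. We bound the two orthogonal pieces separately.

\medskip
\noindent\textbf{Step 1.} Identify $\cH_I$ with $\mathbb C^{q^L}\otimes\mathbb C^{q^L}$, so that the maps $\Lambda_{A,1}$ are the operators on the first factor. The projection of $X$ onto these is the partial trace over the second factor, tensored with $q^{-L}\Id$. Since $X\ge0$ and $\Tr X\le1$, its squared norm is at most $q^{-L}$. The same holds for the maps $\Lambda_{1,B}$.

The remaining direction in $\cK_I$ is $\Pi_I-q^{-2L}\Id$, whose squared norm is $1-q^{-2L}$. Pairing $X$ with it over $I$ gives a difference of two positive operators. Their traces are $H=H(u;x-1,x+L-1)$ and at most $q^{-2L}$. Hence
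\[
\|X_1\|_\HS^2\le2q^{-L}+\frac{(H+q^{-2L})^2}{1-q^{-2L}}\le H^2+\Con q^{-L}.
\]

\noindent\textbf{Step 2.} We claim that $\cK_I^\perp$ is spanned by the spaces $\cK_{\{i,j\}}^\perp\otimes\End(\cH_{I\setminus\{i,j\}})$, for $i\ne j$ in $I$. They are contained in it by \eqref{Kperp}.

Let $A\ne B$ be strings, neither equal to $1$. Choose a site $i$ where they differ. At least one of them is nontrivial at $i$, so we can choose $j\ne i$ such that both are nontrivial on $\{i,j\}$. Then $\Lambda_{A,B}$ lies in the space attached to $\{i,j\}$. That space also contains $\Lambda_{A,A}-\Lambda_{A',A'}$ whenever $A$ and $A'$ agree off $\{i,j\}$ and are both nontrivial on $\{i,j\}$. Such moves connect all nontrivial strings, which proves the claim.

\medskip
\noindent\textbf{Step 3.} The value of $\fD_{x,z}$ is unchanged by unitaries acting within $(-\infty,x-1]$, within $[x+2,z]$, or within $(z,\infty)$. So in $\E[\fD_{x,z}(u+M)\mid\cF_u]$ we may discard every gate outside the backward light cones of $\{x,x+1\}$ and $\{z,z+1\}$. Let
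\[
J=[x-M,x+M+1]\cup[z-M,z+M+1],
\]
where the second interval is absent if $z=\infty$. Trace out the sites outside $J\cup[x,z]$, and expand in an orthonormal basis for the sites of $[x,z]\setminus J$. The conditional expectation becomes a sum of values of one fixed nonnegative form on $\End(\cH_J)$. The quantity $\|X_2\|_\HS^2$ becomes the corresponding sum for a second such form. It suffices to show that the second form vanishes wherever the first does.

Suppose the first form vanishes at some element. By continuity and full support, the dissipation at time $u+M$ then vanishes for \emph{every} choice of the intervening gates. Take all of these gates to be the identity, except for swaps inside $I$. In $M$ layers, swaps can carry any two sites $i,j\in I$ to $x,x+1$. By Lemma \ref{l:diss}, the partial trace of the element onto $J\cap[x,z]$ is therefore orthogonal to $\cK^\perp_{\{i,j\}}$ tensored with anything. By Step 2, the second form vanishes.
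\end{proof}

\subsection{Comparison of two operators}

\begin{prop}\label{p:comp}
For each $K\ge1$ there is a sequence $\e_K(s)\to0$ with the following property. If $O$ and $O'$ are supported in $(-\infty,K\sqrt s]$ and have norm at most $1$, then
\[
\sum_{s\le u<2s}\sum_x\omega(x-vu)\,\E(\xi-\xi')(u,x)^2\le\Con\sum_y\omega(y)\,(F-F')(0,y)^2+\e_K(s)\sqrt s .
\]
\end{prop}

\begin{proof}
The component of $R_y$ along the rank one projection $\Pi_{(y,\infty)}$ has coefficient $F(y)$. Let $h_y^*=h_y-F(y)^2$ be the squared norm of the remainder. Then
\[
\|R_y-R'_y\|_\HS^2\le(F-F')(y)^2+2h_y^*+2h_y'^* .
\]
Apply Lemma \ref{l:sum} to \eqref{heq} for the difference, starting from a time $u\in[s/2,s)$. It bounds the left side of the proposition by
\begin{equation}\label{avg}
\Con\sum_y\omega(y-vu)\,\E\big[(F-F')(u,y)^2+h_y^*(u)+h_y'^*(u)\big].
\end{equation}
We average \eqref{avg} over $u\in[s/2,s)$.

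For the first term, \eqref{Feq} and orthogonality of martingale increments give
\[
\E(F-F')(u,\cdot)^2=\big(P_u^0*(F-F')(0,\cdot)\big)^2+\sum_{j<u}(P_j^0)^2*\E(\xi-\xi')(u-1-j,\cdot)^2 .
\]
By Jensen's inequality and \eqref{omega}, the first summand contributes at most $\Con\sum_y\omega(y)(F-F')(0,y)^2$. For the second, use $|P_j^0|_\infty\le\Con(j+1)^{-1/2}$, then \eqref{omega}, $|\xi|\le W$ and \eqref{energy}. After averaging over $u$, it contributes at most
\[
\Con s^{-1/2}\sum_{u<s}\sum_x\omega(x-vu)\,\E[W^2+W'^2](u,x)\le\Con .
\]

For $h^*$, fix an even $L$. Since $H^2-F^2\le2(H-F)$, Lemma \ref{l:window} and \eqref{holes} give
\[
\E h_y^*(u)\le\Con q^{-L}+2\,\P(y+L+S_u<K\sqrt s)+\Con_L\,\E\fD_{y+1}(u+M).
\]
The weight $\omega(y-vu)$ has total mass of order $\sqrt s$ and is concentrated near $y=vu$, and $v>0$. So the middle term contributes $o(\sqrt s)$. Lemma \ref{l:sum} applied to \eqref{heq} shows that the total weighted dissipation up to time $2s$ is at most $\Con\sqrt s$. So the last term contributes at most $\Con_Ls^{-1/2}$ after averaging. The same bounds hold for $h'^*$, and all of them are uniform in $O$ and $O'$. Let $s\to\infty$, and then $L\to\infty$.
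\end{proof}

\subsection{Local equilibrium}
Let $\mathcal B_s$ be the set of gates $(u,x)$ with $s\le u<2s$ and $|x-vu|\le\sqrt s$. For a fixed operator $O$, put
\[
\cQ_s(O)=|\mathcal B_s|^{-1}\sum_{(u,x)\in\mathcal B_s}\E\,\xi(u,x)^2 .
\]
Given $a\ge0$ and odd $y$, let $\Delta(y)=F(0,y)-F(0,-1)-a(y+1)/2$. This measures the deviation of $O$ from a profile with weight $a$ per gate.

\begin{prop}\label{p:loc}
There are a bounded sequence $\alpha_s$ with $\liminf\alpha_s>0$, and a sequence $\eta_s\to0$, both depending only on $q$, with the following property. Let $(O,a)$ be random and independent of the gates. Suppose that $\E a^2\le A$, and that $\E\Delta(y)^2\le A(|y|+1)$ for odd $|y|\le6s$. Then
\[
\E|\cQ_s(O)-\alpha_sa^2|\le A\eta_s .
\]
\end{prop}

\begin{proof}
For a random field $f$ on gates, write $\tn{f}^2=|\mathcal B_s|^{-1}\sum_{\mathcal B_s}\E f^2$. Here $\E$ includes the average over $(O,a)$. Note that $|\mathcal B_s|$ has order $s^{3/2}$, and that $\omega(x-vu)$ is bounded below on $\mathcal B_s$.

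Endpoints move by at most one gate per layer. We may therefore delete from $O$ all strings with endpoint outside $(-6s+1,6s-1]$. After this, $\E(F(0,y)-F(0,-1))^2\le\Con A(|y|+1)^2$ for all odd $y$.

\medskip
\noindent\textbf{Step 1: truncation.} Let $1\le K\le\sqrt s$, and let $\ell$ be the largest odd integer not exceeding $K\sqrt s$. Split $O=O_{\rm in}+O_{\rm out}$, according to whether the endpoint lies in $(-\ell,\ell]$. The profile $F_{\rm out}(0,\cdot)$ is constant on $[-\ell,\ell]$. Applying \eqref{energy} to each operator, with $b$ the value of its profile at $-1$, gives
\[
\tn{W}^2+\tn{W_{\rm in}}^2\le\Con A,\qquad\tn{W_{\rm out}}^2\le\Con Ae^{-K/2}.
\]
The noise $\xi(u,x)$ is a quadratic form of norm at most $1$ in the component of $O(u)$ that ends in the gate $x$. Hence $|\xi-\xi_{\rm in}|\le2(W_{\rm in}W_{\rm out})^{1/2}+W_{\rm out}$, and so
\[
\tn{\xi-\xi_{\rm in}}\le\Con\sqrt A\,e^{-K/8}.
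\]

\noindent\textbf{Step 2: a reference operator.} Let $O^\flat=\sum V_x$, summed over even $x$ with $|x|<\ell$. Then $\|O^\flat\|^2=\ell$, and $\tn{W^\flat}\le\Con$ by \eqref{energy}. We compare $O_{\rm in}$ with $\sqrt a\,O^\flat$. Their initial profiles differ by $\Delta(\bar y)-\Delta(-\ell)$, where $\bar y$ is the point of $[-\ell,\ell]$ nearest to $y$. This difference has second moment at most $\Con A\ell$. Also $\E\max(\|O_{\rm in}\|^2,a\ell)^2\le\Con A\ell^2$. Apply Proposition \ref{p:comp} conditionally on $(O,a)$, after dividing both operators by the larger norm. This gives
\[
\tn{\xi_{\rm in}-a\xi^\flat}^2\le\Con A\big(Ks^{-1/2}+K^2\e_K(s)\big).
\]
Let $K=K(s)$ tend to infinity so slowly that the bracket tends to zero, and define $\alpha_s=\cQ_s(O^\flat)\le\Con$. By the Cauchy--Schwarz inequality,
\[
\E|\cQ_s(O)-\alpha_sa^2|\le\tn{\xi-a\xi^\flat}\;\tn{\xi+a\xi^\flat}\le A\eta_s,\qquad\eta_s\to0 .
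\]

\noindent\textbf{Step 3: positivity.} Given $\cF_u$, the noise $\xi^\flat(u,x)$ is a function of $U_{u,x}$ that lies in a fixed finite-dimensional space of continuous functions. Its $L^2$ norm therefore dominates a constant multiple of its absolute value at $U_{u,x}=1$. The value there is $(1-r)w^\flat(u,x)-rw^\flat(u,x+1)$, whose mean is
\[
(1-r)^2\,\E W^\flat(u-1,x-1)-r^2\,\E W^\flat(u-1,x+1).
\]
Since $K(s)\to\infty$, equation \eqref{Weq} shows that both expectations tend to $1$, uniformly on $\mathcal B_s$. The mean thus tends to $v>0$, and $\liminf\alpha_s>0$.
\end{proof}

We fix a limit point $\alpha\in(0,\infty)$ of $(\alpha_s)$ and define $\sigma=8\alpha$. Theorem \ref{t:front}(a) shows in the end that the limit point is unique.

\section{The exponential tilt and moment estimates}\label{s:tilt}

From now on we assume the hypotheses of Theorem \ref{t:main}. We fix $\tau_0$, consider times $t\le\tau_0N$, and take $N$ large. The \emph{macroscopic position} of $(t,x)$ is $(t/N,(x-v_\theta t)/\sqrt N)$. ``Locally uniformly'' means uniformly over macroscopic positions in a compact subset of $(0,\tau_0]\times\R$. Define
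\[
Y(t,x)=\sqrt N\,e^{\theta x}m^{-t}W(t,x),\qquad\zeta(t,x)=(B(t,x)-r)\,Y(t,x).
\]
Let $P_j$ be the $j$-step law of the tilted walk, which steps down with probability $r_\theta$. Equations \eqref{Weq} and \eqref{Feq} become
\begin{align}
Y(t)&=P_{t-t_0}*Y(t_0)+\sum_{t_0\le u<t}k_{t-1-u}*\zeta(u),\label{Yeq}\\
\cU^N(t)&=-m^{-1}N^{-1/4}\sum_{0\le u<t}P_{t-1-u}*\zeta(u),\label{Ueq}
\end{align}
where $k_j(z)=m^{-1}\big(e^{-\theta}P_j(z+1)-e^\theta P_j(z-1)\big)$. We use the local central limit theorem for $P_j$, and the binomial bounds
\[
P_j(z)\le\frac{\Con}{\sqrt{j+1}}\exp\Big(-\frac{(z-v_\theta j)^2}{\Con(j+1)}\Big),\qquad|P_j(\cdot+2)-P_j|_1\le\frac{\Con}{\sqrt{j+1}} .
\]
For $f\ge0$, put $|f|_*=\sup_zN^{-1/2}\sum_{|x-z|\le\sqrt N}f(x)$. The first bound gives
\begin{equation}\label{smooth}
|P_j*f|_\infty\le\Con\sqrt{N/(j+1)}\;|f|_* .
\end{equation}
The hypotheses on $\nu_N$ give $|Y(0)|_*\le\Con$. They also give
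\begin{equation}\label{mean}
\E Y(t,x)=2\bar Z\big(t/N,(x-v_\theta t)/\sqrt N\big)+o(1)\quad\text{locally uniformly.}
\end{equation}
The factor $2$ is the spacing of the gates.

The Fourier transform of $k_j$ satisfies
\[
|\hat k_j(\lambda)|^2=4m^{-2}(\sin^2\lambda+\sinh^2\theta)\big(1-4r_\theta(1-r_\theta)\sin^2\lambda\big)^j .
\]
Summing the geometric series in the $\sin^2\lambda$ term, we obtain for any finitely supported $f$ and any $b_j\in[0,1]$,
\begin{equation}\label{kernel}
\sum_jb_j\,|f*k_j|_2^2\le\frac{1+o(1)}{r(1-r)}\,|f|_2^2+\Con\theta^2|f|_1^2\sum_j\frac{b_j}{\sqrt{j+1}} .
\end{equation}

\begin{prop}\label{p:mom}
There is $p\in(2,4)$ such that $f(t,x)=\|Y(t,x)\|_p^2$ satisfies, for each $\delta\in(0,\tau_0]$,
\[
\sum_{t\le\delta N}|f(t)|_*\le\Con N\sqrt\delta,\qquad\sup_{\delta N\le t\le\tau_0N}|f(t)|_\infty\le\Con_\delta .
\]
\end{prop}

\begin{proof}
We use the following inequality \cite{Rio}: a martingale with initial value $M_0$ and increments $d_i$ satisfies $\|M_n\|_p^2\le\|M_0\|_p^2+(p-1)\sum_i\|d_i\|_p^2$ for $p\ge2$. Since $|B-r|\le1$, Lemma \ref{l:gap} gives $\|\zeta\|_p^2\le\kappa^{2/p}f$. Choose $p\in(2,4)$ such that
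\[
\beta:=(p-1)\kappa^{2/p}<r(1-r).
\]
Revealing the gates one at a time in \eqref{Yeq}, we get
\[
f(t)\le f_0(t)+\beta\sum_{t_0\le u<t}k_{t-1-u}^2*f(u),\qquad f_0(t):=\|P_{t-t_0}*Y(t_0)\|_p^2\le P_{t-t_0}*f(t_0).
\]
By \eqref{kernel}, there are $\gamma_0\ge1$ and $\eta>0$ such that $\beta\sum_je^{-\gamma(j+1)/N}|k_j|_2^2\le1-\eta$ for all $\gamma\ge\gamma_0$ and all large $N$. Let $|\cdot|$ be either $|\cdot|_*$ or $|\cdot|_\infty$. Convolution with $k_j^2$ has norm at most $|k_j|_2^2$ for $|\cdot|$. Therefore the sum and the maximum of $e^{-\gamma t/N}|f(t)|$ over $t_0\le t\le\tau_0N$ are each at most $\eta^{-1}$ times the same quantity for $f_0$. We use this three times.

First take $t_0=0$. By \eqref{smooth},
\[
|f_0(t)|_*\le|P_t*Y(0)|_\infty\,|Y(0)|_*\le\Con\sqrt{N/(t+1)}.
\]
The sum bound with $\gamma=\max(\gamma_0,1/\delta)$ gives the first claim.

In particular, some $t_0\in[\delta N/4,\delta N/2)$ has $|f(t_0)|_*\le\Con_\delta$. Starting there, \eqref{smooth} gives $|f_0(t)|_\infty\le\Con_\delta\sqrt{N/(t-t_0+1)}$. The sum bound then yields some $t_1\in[\delta N/2,\delta N)$ with $|f(t_1)|_\infty\le\Con_\delta$.

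Finally, start from $t_1$ and use the bound on the maximum.
\end{proof}

For $\varphi\in C_c((0,\infty)\times\R)$, let $\varphi_N(u,x)$ be its value at the macroscopic position of $(u,x)$. Define the martingale
\[
M_\tau^N(\varphi)=-2N^{-3/4}\sum_{u<\lfloor N\tau\rfloor}\sum_x\varphi_N(u,x)\,\zeta(u,x).
\]
We will test it against the truncated heat kernels
\[
\varphi^\e_{\tau,\chi}(s,y)=g_{\tau-s}(\chi-y)\,\min\Big\{1,\ \big(\tfrac s\e-1\big)_+,\ \big(\tfrac{\tau-s}\e-1\big)_+,\ \big(\tfrac1\e-|y|\big)_+\Big\}.
\]
The field $Y$ fluctuates at order one from gate to gate. Its local density is represented by
\[
\bar Y(t)=P_n*Y(t-n)=\E[Y(t)\mid\cF_{t-n}],\qquad n=\lfloor N^{3/4}\rfloor .
\]

\begin{lem}\label{l:approx}
Locally uniformly, the following hold.
\begin{enumerate}
\item[(a)] $\lim_{\e\to0}\limsup_{N\to\infty}\|\cU^N(t_N,y_N)-M_\tau^N(\varphi^\e_{\tau,\chi})\|_2=0$.
\item[(b)] $\|\bar Y(t,x)-\E Y(t,x)-2c\,\cU^N(t,x-1)\|_2\to0$.
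\end{enumerate}
\end{lem}

\begin{proof}
Let $t\ge\delta N$. The terms of \eqref{Ueq} are orthogonal. We bound their contributions to the second moment using Proposition \ref{p:mom}, \eqref{smooth} and $P_j^2\le|P_j|_\infty P_j$. For $\e\le\delta/4$:
\begin{itemize}
\item the times $u\le2\e N$ contribute at most $\Con_\delta\sqrt\e$;
\item the last $j\le\delta N/2$ times contribute at most $\Con_\delta\sqrt{j/N}$;
\item the gates at macroscopic distance more than $1/(2\e)$ contribute at most $\Con\e^2$, by the Gaussian bound on $P_j$.
\end{itemize}
The same bounds hold for the corresponding terms of $M^N_\tau(\varphi^\e_{\tau,\chi})$. On the remaining gates,
\[
P_j(z)=2N^{-1/2}\big[g_{j/N}((z-v_\theta j)/\sqrt N)+o(1)\big],
\]
which proves (a). The same estimates give $\sup_y\|\cU^N(t,y)\|_2\le\Con_\delta$.

For (b), the definitions give
\[
(Y-\E Y)(t,x)=N^{1/4}\big[e^\theta\,\cU^N(t,x-1)-e^{-\theta}\,\cU^N(t,x+1)\big].
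\]
Take this identity at time $t-n$ and convolve with $P_n$. The result is
\[
2N^{1/4}\sinh\theta\;\big(P_n*\cU^N(t-n)\big)(x-1),
\]
up to an error of order $N^{1/4}n^{-1/2}\to0$ in $L^2$. Now $2N^{1/4}\sinh\theta\to2c$. Also $P_n*\cU^N(t-n)$ differs from $\cU^N(t)$ by the last $n$ terms of \eqref{Ueq}, which vanish in $L^2$.
\end{proof}

\section{Analysis of the quadratic variation}\label{s:qv}

We now insert Proposition \ref{p:loc} into the tilted process. The result is a Boltzmann--Gibbs principle, and it plays the role of the estimate for the quadratic martingale field in \cite[Section 5]{DDP}.

\begin{prop}\label{p:bg}
For every $\varphi\in C_c((0,\tau_0)\times\R)$,
\[
\lim_{N\to\infty}\E\Big|N^{-3/2}\sum_{t,x}\varphi_N(t,x)\big(\zeta(t,x)^2-\alpha\,\bar Y(t,x)^2\big)\Big|=0 .
\]
\end{prop}

\begin{proof}
Fix $s$. Constants below may depend on $\varphi$, but they depend on $s$ only where indicated.

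\medskip
\noindent\textbf{Step 1.} Let $\mathcal A(t,x)$ be the average of $\zeta(t+u,x+z)^2$ over $(u,z)\in\mathcal B_s$. Since $\varphi$ is uniformly continuous and $\E\zeta^2$ is bounded near its support, replacing $\zeta^2$ by $\mathcal A$ costs $o(1)$ in $L^1$. Next put
\[
d_t=N^{-1/2}\sum_x\varphi_N(t,x)\big(\mathcal A(t,x)-\E[\mathcal A(t,x)\mid\cF_t]\big).
\]
These variables are bounded in $L^{p/2}$. They are martingale differences along each residue class of $t$ modulo $2s$. The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum d_i|^{p/2}\le2\sum\E|d_i|^{p/2}$ for such sequences, as $1<p/2<2$. Hence
\[
\Big\|N^{-1}\sum_td_t\Big\|_{p/2}\le\Con_sN^{2/p-1}\to0 .
\]
So we may replace $\mathcal A$ by its conditional expectation.

\medskip
\noindent\textbf{Step 2.} Let $O^{t,x}$ be $O(t)$, translated by $-x$ and multiplied by $(\sqrt Ne^{\theta x}m^{-t})^{1/2}$. It is independent of the later gates. Its weight in the gate $z$ is $e^{-\theta z}Y(t,x+z)$, and its noise at $(u,z)$ is $e^{-\theta z}m^u\zeta(t+u,x+z)$. Therefore
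\[
\E[\mathcal A(t,x)\mid\cF_t]=(1+o(1))\,\cQ_s(O^{t,x}).
\]

We check the hypotheses of Proposition \ref{p:loc} with $a=\bar Y(t,x)$. Clearly $\E a^2\le\Con$. For odd $|y|\le6s$, let $I_y$ be the set of even integers between $-1$ and $y$. Up to sign,
\[
\Delta(y)=\sum_{z\in I_y}\big(e^{-\theta z}Y(t,x+z)-\bar Y(t,x)\big).
\]
The factors $e^{-\theta z}$ may be dropped at a cost $o(1)$ in $L^2$. Moreover
\[
\|\bar Y(t,x+z)-\bar Y(t,x)\|_2\le\Con\,|P_n(\cdot+z)-P_n|_1\to0 .
\]
By \eqref{Yeq} with $t_0=t-n$, and by \eqref{kernel},
\[
\Big\|\sum_{z\in I_y}(Y-\bar Y)(t,x+z)\Big\|_2^2\le\Con|I_y|+\Con\theta^2|I_y|^2\sqrt n=\Con|I_y|+o(1).
\]
So the hypotheses hold for all large $N$, with a constant $A$ that does not depend on $s$.

\medskip
\noindent\textbf{Step 3.} Proposition \ref{p:loc} now bounds the $\limsup$ of the expectation in the statement by $\Con(\eta_s+|\alpha_s-\alpha|)$. Let $s\to\infty$ along a subsequence on which $\alpha_s\to\alpha$.
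\end{proof}

\section{Solving the martingale problem}\label{s:mp}

In this section we prove Theorem \ref{t:main}. We then deduce all the other statements of the introduction, except those involving $C$.

\begin{proof}[Proof of Theorem \ref{t:main}]
\textbf{Step 1: tightness.} By Proposition \ref{p:mom} and the martingale inequality used in its proof,
\[
\|M_\tau^N(\varphi)-M_{\tau'}^N(\varphi)\|_p^2\le\Con\,\big(|\tau-\tau'|+N^{-1}\big)\sup|\varphi|^2,
\]
where $\Con$ depends on the support of $\varphi$. Since $p>2$, Kolmogorov's criterion shows that the linear interpolations of $M^N(\varphi)$ are tight in $C[0,\tau_0]$. Pass to a subsequence along which they converge jointly for a countable dense set of $\varphi$. By the same bound, the limit $M$ extends linearly to all $\varphi$, and joint convergence persists.

By Lemma \ref{l:approx}(a), $M_\tau(\varphi^\e_{\tau,\chi})$ has an $L^2$ limit $\cU(\tau,\chi)$ as $\e\to0$. Any finitely many values of $\cU^N$ converge to those of $\cU$, jointly with $M$. For fixed $\e$, the function $\varphi^\e_{\tau,\chi}$ depends continuously on $(\tau,\chi)$ in the uniform norm. So $\cU^N$ is asymptotically equicontinuous in $L^2$ on compact sets, and $\cU$ is $L^2$-continuous. It is adapted to the filtration of $M$, and we take a predictable version. Put $Z=\bar Z+c\,\cU$.

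\medskip
\noindent\textbf{Step 2: quadratic variation.} The process
\[
M_\tau^N(\varphi)^2-4N^{-3/2}\sum_{u<\lfloor N\tau\rfloor}\sum_x\varphi_N(u,x)^2\,\zeta(u,x)^2
\]
is a martingale. Proposition \ref{p:bg} replaces $\zeta^2$ by $\alpha\bar Y^2$; the sharp cutoff at time $\tau$ is handled by continuous approximation and Proposition \ref{p:mom}. By \eqref{mean} and Lemma \ref{l:approx}(b), $\bar Y$ may be replaced by $2(\bar Z+c\,\cU^N)$. By equicontinuity, the resulting sum is approximated in $L^1$ by Riemann sums over a fixed macroscopic grid. There are $N^{3/2}/2$ gates per unit of macroscopic area. So the subtracted term converges, jointly with $M^N$, to
\[
4\alpha\cdot4\cdot\tfrac12\int_0^\tau\!\!\int_\R\varphi^2Z^2=\sigma\int_0^\tau\!\!\int_\R\varphi^2Z^2 .
\]
The $L^p$ bounds give uniform integrability. Hence $M(\varphi)$ is a continuous martingale with this quadratic variation.

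\medskip
\noindent\textbf{Step 3: identification.} Thus $M$ is an orthogonal martingale measure with intensity $\sigma Z^2$. As in \cite{KS}, define $\Xi$ by $dM/(\sqrt\sigma Z)$ where $Z\ne0$, and by an independent white noise elsewhere. By L\'evy's theorem $\Xi$ is a white noise, and $dM=\sqrt\sigma Z\,d\Xi$. Letting $\e\to0$ in $M_\tau(\varphi^\e_{\tau,\chi})$ gives \eqref{mild}.

It remains to check that \eqref{mild} determines the law. For $c=0$ this is clear. For $c\ne0$ and a random field $X$, put
\[
\mathcal N_X(\tau)=\sup_z\int_z^{z+1}\E X(\tau,\chi)^2\,d\chi .
\]
Since $\E\bar Y^2\le f$, Proposition \ref{p:mom} and Fatou's lemma show that $\mathcal N_Z\in L^1(0,\tau_0)$. By the It\^o isometry,
\[
X'=\int\!\!\int g\,X\,d\Xi\quad\Longrightarrow\quad\mathcal N_{X'}(\tau)\le\Con\int_0^\tau(\tau-s)^{-1/2}\,\mathcal N_X(s)\,ds .
\]
So the Picard map of \eqref{she} is a contraction for the norm $(\int_0^{\tau_0}e^{-\gamma\tau}\mathcal N_X\,d\tau)^{1/2}$ when $\gamma$ is large. Hence $Z$ is the limit of the Picard iterates, which is the usual mild solution. All subsequential limits therefore have the same law.
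\end{proof}

\begin{proof}[Proof of Theorem \ref{t:front}(a),(b)]
Here $\nu_N=\delta_0$, so (b) is Theorem \ref{t:main} with $c=0$.

For (a), the sum $\sum_yy\,w(t,y)$ differs from $\sum_xxW(t,x)$ by at most $1$. By \eqref{Weq}, the latter has increments $v-2\sum_x\xi(t,x)$. So the quantity in (a) at time $N$ equals $M^N_1(1)+o(1)$, where the test function is the constant $1$.

To remove the restriction to compact support, apply \eqref{energy} with $y_0=j\sqrt s$ and $b=F(0,y_0)$, for $j\in\mathbb Z$. Its right side is at most $\Con\sqrt s\,e^{-|j|}$. Taking $s=\lceil\e N\rceil$ and summing over $j$ shows that the times before $\e N$ contribute at most $\Con\sqrt\e$ to the variance. Taking $s=N$ shows that the gates at large macroscopic distance contribute arbitrarily little. By Step 2 above, the limit is a centered Gaussian with variance $\sigma\int_0^1\int_\R g_s^2=\sigma/\sqrt{\pi D}$.
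\end{proof}

\begin{proof}[Proof of Theorem \ref{t:otoc} for $T$ and $F$, and of Theorem \ref{t:ent}]
Let $c>0$. At a cut $(t,y)$,
\[
cN^{1/4}e^{\theta y}m^{-t}\,\E T(t,y)=\theta\sum_{x>y}e^{-\theta(x-y)}\,\E Y(t,x).
\]
The weights have total mass tending to $1/2$, and they are concentrated on the scale $N^{1/4}\ll\sqrt N$. By \eqref{smooth} and \eqref{mean}, the right side tends to $\bar Z$. Theorem \ref{t:main} then gives
\begin{equation}\label{tail}
|c|N^{1/4}e^{\theta y_N}m^{-t_N}\,T(t_N,y_N)\Rightarrow\bar Z+c\,\cU=Z .
\end{equation}
For $c<0$, use $F(t,y)=\sum_{x<y}W(t,x)$ and $F-\E F=-(T-\E T)$. The same argument gives \eqref{tail} with $F$ in place of $T$. Taking $\mu=\delta_0$ and using $Z>0$ proves these cases of Theorem \ref{t:otoc}.

For Theorem \ref{t:ent}, let $O=\bigotimes_{|y|\le N^2}(q\rho_N)$. If $|y|+t<N^2$, the ends of the chain lie outside the backward light cone, and
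\[
\|\Pi_{(y,\infty)}O(t)\|^2=q^{y+N^2+1}e^{-S_2(t,y)} .
\]
At $t=0$ this equals $e^{|\theta|(y+N^2+1)}$. Let $O_N$ be $O-1$ divided by $(N^{1/4}e^{|\theta|(N^2+1)})^{1/2}$. Then $\nu_N$ gives mass $(1+o(1))N^{-1/2}$ to each site of the chain, so $\mu$ is Lebesgue measure. The left side of \eqref{tail}, with $F$ in place of $T$, equals
\[
m^{-t_N}\exp\big(S_2(0,y_N)-S_2(t_N,y_N)\big)+o(1).
\]
Taking logarithms completes the proof.
\end{proof}

\section{The local OTOC}\label{s:local}

Theorem \ref{t:front}(c) and the remaining case of Theorem \ref{t:otoc} are immediate from the next proposition, together with Theorem \ref{t:front}(b) and \eqref{tail}.

\begin{prop}\label{p:local}
Let $O$ be as in Theorem \ref{t:front}, and let $c\ge0$. Then
\[
\E|C(t_N,y_N)-T(t_N,y_N)|=o\big(\E T(t_N,y_N)\big).
\]
\end{prop}

We first show that an operator without long runs of identities becomes locally maximally mixed. Let $L_s$ be an even integer nearest to $\sqrt s$.

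\begin{lem}\label{l:therm}
There is a sequence $\e(s)\to0$ with the following property. Let $\|O\|=1$, and let $b=\sum H(0;y,y+L_s)$, summed over odd $|y|\le2s$. Then for $i\in\{0,1\}$,
\[
\E|\langle O(s),V_iO(s)V_i^\dagger\rangle|^2\le\Con b+\e(s).
\]
\end{lem}

\begin{proof}
For $y<z$, let $h^\circ_{y,z}=h_{y,z}-q^{-2(z-y)}$. This is the squared norm of the traceless part of $R_{y,z}$. Put $h^\circ_{y,z}=0$ for $y\ge z$. Choose a cut $(s,y_0)$ with $i\in(y_0,y_0+2]$. Since $\Lambda_{V,V}$ is traceless, it suffices to bound $\E h^\circ_{y_0,y_0+2}(s)$.

Apply the mirror image of Lemma \ref{l:diss} to the gate at $z$, dropping its dissipation. Then apply the lemma itself to the gate at $y$. This shows that $h_{y,z}$ is a subsolution for the pair of walks in Lemma \ref{l:holes}. The function $q^{-2(z-y)}$ is harmonic for this pair, so $h^\circ$ is also a subsolution. Let $y_j^+$ start from $y_0+2$, independently of the circuit, and define
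\[
f(u,y)=\E h^\circ_{y,\,y^+_{s-u}}(u),\qquad d(u,x)=\E\big[\fD_{x,\,y^+_{s-u}}(u);\ y^+_{s-u}\ge x+3\big].
\]
Then $f$ and $d$ satisfy the hypothesis of Lemma \ref{l:sum} for $0\le u<s$, and $f\le1$. Consequently
\begin{equation}\label{two}
\sum_{u<s}\sum_x\omega(x+v(s-u))\,d(u,x)\le\Con\sqrt s .
\end{equation}
For $u\le s/2$, the Gaussian bound on $P^0_{s-u}$ also gives
\begin{equation}\label{back}
f(s,y_0)\le\sum_yP^0_{s-u}(y_0-y)f(u,y)\le\Con s^{-1/2}\sum_y\omega(y+v(s-u))\,f(u,y).
\end{equation}

Fix an even $L$, and let $u\in[s/4,s/2)$. At a cost $o(1)$ in \eqref{back}, we may assume that $-y$ and $z=y^+_{s-u}$ are both within $s^{2/3}$ of $v(s-u)$. For such $y$, \eqref{dual} gives $\E H(u;y,y+L)\le q^{-2L}+b+o(1)$, because the two walks end at distance at least $L_s$ with probability tending to one. For such $z$, the binomial formula gives $\P(y^+_{s-u}=z)\le\Con_L\P(y^+_{s-u-M}=z)$. Lemma \ref{l:window} therefore yields
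\[
f(u,y)\le b+\Con q^{-L}+\Con_L\,d(u+M,y+1)+o(1).
\]
Insert this into \eqref{back}, average over $u\in[s/4,s/2)$, and use \eqref{two}. We obtain
\[
f(s,y_0)\le\Con b+\Con q^{-L}+\Con_L/s+o(1),
\]
uniformly in $O$. Let $s\to\infty$, and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Write $(t,x)=(t_N,y_N)$ and $e_N=\E T(t,x)$. We need three facts about the averaged tail:
\begin{itemize}
\item $e_N\ge e^{-\Con\sqrt N}$ for large $N$;
\item $\E T(t-j,x+z)/e_N\to1$ for fixed $j$ and $z$;
\item $\E T(t-j,x+z)\le\Con e^{\Con\theta(j+|z|)}e_N$ for all $j\le t/2$ and all $z$.
\end{itemize}
For $c>0$ they follow from the formula preceding \eqref{tail}, with \eqref{smooth} and \eqref{mean}. For $c=0$ they follow from the central limit theorem. Here $\Con$ may depend on $(\tau,\chi)$.

Fix a large $s$. Split $O(t-s)=O_1+O_2+O_3$, according to whether the endpoint lies in $(-\infty,x-2s]$, in $(x-2s,x+3s]$, or in $(x+3s,\infty)$. Evolve each piece for $s$ further layers. The first piece then commutes with $V_x$ and does not contribute to $T(t,x)$. The second has $\E\|O_2\|^2=o(e_N)$. The third still has all its endpoints to the right of $x$. Since $\sqrt C$ and $\sqrt T$ are seminorms of the operator, it follows that
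\begin{equation}\label{CT}
\E|C(t,x)-T(t,x)|\le\E|\langle O_3(t),V_xO_3(t)V_x^\dagger\rangle|+o(e_N).
\end{equation}

Let $(t-s,y)$ be a cut with $|y-x|\le2s+1$. The weight of the strings of $O_3$ that are trivial on $(y,y+L_s]$ is at most $H(t-s;y,y+L_s)-F(t-s,y)$. We estimate its mean by \eqref{holes}. Chernoff's bound gives $\P(\vartheta=j)\le\Con e^{-(j+L_s)/\Con}$ and $\P(y^+_{t-s}<0)\le\Con e^{-N/\Con}$. By the Markov property at time $\vartheta$ and the facts above, the mean is at most
\[
\Con e_N\sum_je^{-(j+L_s)/\Con}\,e^{\Con\theta(j+s)}+\Con e^{-N/\Con}\le\Con e^{-L_s/\Con}\,e_N
\]
for large $N$.

Now apply Lemma \ref{l:therm} to a translate of $O_3/\|O_3\|$, conditionally on $\cF_{t-s}$, and use the Cauchy--Schwarz inequality. The expectation on the right of \eqref{CT} is at most
\[
\Con e_N\big(se^{-L_s/\Con}+\e(s)\big)^{1/2}.
\]
Letting $N\to\infty$ and then $s\to\infty$ completes the proof.
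\end{proof}

\end{document}
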